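\documentclass[reqno, a4paper, 10pt, oneside]{amsart}
\usepackage{amsmath, amssymb, amsthm, enumerate, geometry, hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\di}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}

\title[Root solutions for non-Markov processes]{Root Solutions to the Skorokhod Embedding Problem for Fractional Brownian Motion and Other Non-Markov Processes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct Root's barrier solution to the Skorokhod embedding problem for continuous processes which need be neither Markov nor semimartingales. For fractional Brownian motion with any Hurst index $H\in(0,1)$ we prove that a law $\mu$ is embedded by a Root barrier if and only if
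\[
\int_0^\infty \mu(|x|>y)^{H/(1-H)}\,\di y<\infty .
\]
This is a moment condition only when $H=1/2$. It also suffices for delayed and multi-marginal embeddings.

We then prove Skorokhod's theorem for this process. From a suitable starting point, Root's stopping time $\tau$ satisfies $\E[\tau^{pH}]\asymp\inf_c\int|x-c|^p\mu(\di x)$ for every $p>(1-H)/H$, and no stopping time improves on this by more than a constant factor. The uniform law is embedded in bounded time. The criterion and the moment bounds hold for a class of self-similar Gaussian processes, with $1-H$ replaced by the persistence exponent.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $(X_t)_{t\ge0}$ be a continuous real-valued process and $\mu$ a probability measure on $\R$. The \emph{Skorokhod embedding problem} asks for a stopping time $\tau$, preferably a small one, such that
\begin{equation}\label{SEP}
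\tau<\infty\ \text{ almost surely and }\ X_\tau\sim\mu. \tag{{\sf SEP}}
\end{equation}
For Brownian motion, Skorokhod \cite{Sk} showed that a centred law can be embedded with $\E[\tau]$ equal to its variance. Many later solutions are surveyed in \cite{Ob}.

This article concerns the solution of Root \cite{Root}. A \emph{Root barrier} is a non-empty closed set $R\subseteq[0,\infty)\times\R$ which contains, with each point $(t,x)$, the half-line $[t,\infty)\times\{x\}$. Thus $R=\{(t,x):t\ge r(x)\}$ for a lower semicontinuous \emph{barrier function} $r:\R\to[0,\infty]$. Following Cox and Grass \cite{CG}, we allow for a finite \emph{delay} stopping time $\eta$, and we speak of a \emph{Root solution} if
\begin{equation}\label{dSEP}
\tau=\inf\{t\ge\eta:(t,X_t)\in R\}\ \text{ solves \eqref{SEP}}. \tag{{\sf dSEP}}
\end{equation}
When no delay is mentioned, $\eta=0$. Using each solution as the delay for the next embeds several marginals in turn.

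This definition mentions neither martingales nor the Markov property, whereas the theory around it rests on them. Our aim is to find out what remains of Root's theorem when both are removed.

\subsubsection*{Summary of Markovian Results}
For Brownian motion, existence is due to Root \cite{Root} and uniqueness to Loynes \cite{Lo}; non-centred laws are treated in \cite{Wa}. Rost \cite{Rost} proved that Root's time minimises $\E[F(\tau)]$ for increasing convex $F$, which is the basis of the robust bounds for variance options in \cite{CW}. The barrier can be obtained from optimal transport \cite{BCH}, or from an optimal stopping problem for the potential of the stopped law. The second approach covers several marginals \cite{COT}, general delays \cite{CG} and a large class of Markov processes \cite{GOZ}.

For fractional Brownian motion with $H\ne1/2$ these tools are not available: potentials and convex order no longer describe the stopped laws, and the future of one path cannot be attached to the past of another. To our knowledge, neither a barrier solution nor an analogue of Skorokhod's theorem was known for this process. General processes have been considered in the related inverse first-passage problem \cite{KS}, where the law of $\tau$ is prescribed instead of that of $X_\tau$.

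\subsubsection*{Non-Markovian Extensions}
For compactly supported laws we obtain Root solutions under mild path conditions alone, see Theorem \ref{thm:general}. For other laws the answer depends on the process, and we determine it completely in the following class.

\begin{definition}\label{def:V}
Let $H>0$ and let $W$ be a Brownian motion with augmented filtration $(\F_t)$. A \emph{self-similar Volterra process} of index $H$ is the continuous version of
\[
X_t=t^{H-1/2}\int_0^t f(s/t)\,\di W_s,\qquad X_0=0,
\]
where $f:(0,1)\to(0,\infty)$ satisfies $\int_0^1f^2=1$ and, for some $C,\kappa>0$,
\begin{equation}\label{eq:V}
\int_0^\eps f(s)^2\,\di s+\E\big[(X_{1+\eps}-X_1)^2\big]\le C\eps^\kappa,\qquad 0<\eps\le1 .
\end{equation}
\end{definition}

Fractional Brownian motion is of this form for every $H\in(0,1)$. Its Molchan--Golosov kernel is positive with $f(s)=O(s^{-|H-1/2|})$ as $s\to0$, and $X$ generates the same filtration as $W$, see \cite{DU}. The Riemann--Liouville processes, for which $f(s)=\sqrt{2H}(1-s)^{H-1/2}$, are further examples.

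The \emph{persistence exponent} $\gamma>0$ of $X$ is defined by
\begin{equation}\label{eq:gamma}
\P[X\ge-1\text{ on }[0,T]]=T^{-\gamma+o(1)},\qquad T\to\infty .
\end{equation}
Its existence is part of Proposition \ref{prp:pers}. For fractional Brownian motion, Molchan \cite{Mo} proved that $\gamma=1-H$. We set
\[
\theta:=\gamma/H,\qquad \bar\mu(y):=\mu(\{x:|x|>y\}),\qquad \Lambda(\mu):=\int_0^\infty\bar\mu(y)^{1/\theta}\,\di y .
\]

\begin{theorem}\label{thm:criterion}
Let $X$ be a self-similar Volterra process. A probability measure $\mu$ has a Root solution if and only if $\Lambda(\mu)<\infty$. In that case one Root solution is almost surely less than or equal to every other.
\end{theorem}

For Brownian motion $\theta=1$, and the criterion says that $\mu$ is integrable. In general it describes the Lorentz space $L^{\theta,1}$ rather than $L^\theta$. For instance, if $\bar\mu(y)\sim y^{-\theta}(\log y)^{-a}$, then a barrier exists exactly when $a>\theta$, while the moment of order $\theta$ is finite exactly when $a>1$. For fractional Brownian motion, the Cauchy law has a Root solution exactly when $H>1/2$, and finite variance guarantees one exactly when $H>1/3$.

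The proof of sufficiency allows for delays and gives the following.

\begin{corollary}\label{cor:multi}
Let $X$ be a fractional Brownian motion, $\tau_0$ a finite stopping time and $\Lambda(\mu_k)<\infty$ for $k=1,\dots,n$. Then there are Root barriers $R_1,\dots,R_n$ such that the times $\tau_k=\inf\{t\ge\tau_{k-1}:(t,X_t)\in R_k\}$ are finite and satisfy $X_{\tau_k}\sim\mu_k$.
\end{corollary}

No order between the marginals is needed here, since the stopping times are only required to be finite. Skorokhod's theorem asks for more. The trivial embedding, which waits for $X$ to hit an independent sample of $\mu\neq\delta_0$, has $\E[\tau^{pH}]=\infty$ for all $p>\theta$. To do better for Brownian motion one starts at the mean of $\mu$. Our second theorem shows that a suitable starting point exists in general. Write $M_p(\mu):=\inf_c\int|x-c|^p\mu(\di x)$.

\begin{theorem}\label{thm:centred}
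Let $X$ be a self-similar Volterra process and $\Lambda(\mu)<\infty$. Then there exist $m\in\R$ and a Root solution $\tau$ embedding $\mu$ in $m+X$ with the following properties.
\begin{enumerate}[(i)]
\item $\P[\tau>t]=o(t^{-\gamma})$ as $t\to\infty$.
\item For each $p>\theta$ there is a constant $C_p$, depending only on $p$ and the law of $X$, such that
\[
\E[\tau^{pH}]\le C_p\,M_p(\mu)\le C_p^2\,\E[\sigma^{pH}]
\]
for every finite stopping time $\sigma$ for which the law of $X_\sigma$ is a translate of $\mu$.
\item If $\mu$ is symmetric about $0$, then $m=0$.
\item If $X$ is a fractional Brownian motion, and $\mu$ is carried by a compact interval on which it has a density bounded away from zero, then $\tau$ is bounded.
\end{enumerate}
\end{theorem}

Property (i) takes the place of uniform integrability. Property (ii) is Skorokhod's theorem together with Rost's optimality up to a constant. In particular $\E[\tau^{2H}]\asymp\operatorname{Var}(\mu)$ for fractional Brownian motion with $H>1/3$. We do not claim exact optimality, and we leave open whether $m$ is unique.

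\subsubsection*{Outline of the Paper}
Section \ref{sec:delayed} treats general continuous processes. As in Root's work we begin with finitely many atoms and take a limit, and we give a pathwise argument which prevents the barriers from escaping to infinity. Section \ref{sec:gauss} provides the Gaussian estimates needed to apply it. Theorem \ref{thm:criterion} and Corollary \ref{cor:multi} are proved in Section \ref{sec:criterion}, and Theorem \ref{thm:centred} in Section \ref{sec:centred}.

\section{Delayed Root Embeddings for General Processes}\label{sec:delayed}

In this section $X$ is a continuous adapted real-valued process and $\eta$ is a finite stopping time.

\subsection{Root solutions to (dSEP)}

\begin{definition}
The pair $(X,\eta)$ is \emph{regular} if the following hold.
\begin{enumerate}
\item[(R1)] Almost surely, $X$ is unbounded above and below and is constant on no interval.
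\item[(R2)] For each non-decreasing right-continuous $a:[0,\infty)\to[-\infty,\infty)$, almost surely there is no $t>0$ at which $X-a$ has a local minimum with value $0$. The same is true for $-X$.
\item[(R3)] Almost surely, $X-X_\eta$ takes both signs in $(\eta,\eta+\delta)$ for every $\delta>0$.
\end{enumerate}
\end{definition}

Regularity is preserved when $X$ is replaced by $m+X$ or by $-X$. By (R1), every Root barrier is hit in finite time.

\begin{theorem}\label{thm:general}
Let $(X,\eta)$ be regular.
\begin{enumerate}[(i)]
\item Every compactly supported $\mu$ has a Root solution to \eqref{dSEP}.
\item Any $\mu$ which has a Root solution to \eqref{dSEP} has a smallest one.
\item Let $\eta=0$ and $X_0=0$, and let the support of $\mu$ have convex hull $[a,b]$. Then for some $m\in[a,b]$ the law $\mu$ is embedded in $m+X$ by a Root barrier with $r(a)=r(b)=0$.
\end{enumerate}
\end{theorem}

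The process $X$ is said to have the \emph{two-way crossing} property if (R3) holds at every finite stopping time. Continuous local martingales with strictly increasing quadratic variation have this property, and Peyre \cite{Pe} proved it for fractional Brownian motion with any Hurst index.

\begin{lemma}\label{lem:R2}
Condition (R2) holds if $X$ has the two-way crossing property, and also if $X$ is centred Gaussian with $\E[X_sX_t]>0$ for all $s,t>0$.
\end{lemma}

\begin{proof}
A local minimum as in (R2) gives rationals $0<s<s'$ such that $X\ge a$ on $[s,s']$, with equality at some point of $(s,s')$. Fix $s$ and $s'$.

In the first case let $\zeta:=\inf\{t\ge s:X_t\le a(t)\}\wedge s'$. On the event in question $\zeta<s'$, and immediately after $\zeta$ there are times $t$ with $X_t<X_\zeta\le a(t)$. So the event is null.

In the second case write $X=X_s\,g+X'$ on $[s,s']$, where $g$ is deterministic, continuous and positive, and $X'$ is independent of $X_s$. Given $X'$, the quantity $\inf_{[s,s']}(X-a)$ is either $+\infty$ or a strictly increasing function of $X_s$. It therefore vanishes with probability zero.
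\end{proof}

\subsection{Taking Limits}
We write $R^N\to R$ for Kuratowski convergence of closed sets: every point of $R$ is a limit of points of $R^N$, and every subsequential limit of such points lies in $R$. Every sequence of Root barriers has a convergent subsequence, whose limit is a Root barrier or empty. It is non-empty if all $R^N$ meet a fixed compact set. The next lemma replaces Root's convergence lemma and its delayed form in \cite{CG}.

\begin{lemma}\label{lem:limit}
Let $(X,\eta)$ be regular, and let $R^N\to R$ be Root barriers with delayed hitting times $\tau^N$ and $\tau$. Then $\tau^N\to\tau$ almost surely.
\end{lemma}

\begin{proof}
Continuity of $X$ gives $\liminf\tau^N\ge\tau$. Fix $\delta>0$. By a \emph{crossing} we mean a point $(q,z)\in R$ together with times $s<s'$ in $[\eta,\tau+\delta]$ such that $q<s$ and $z$ lies strictly between $X_s$ and $X_{s'}$. A crossing forces $\tau^N\le s'$ for large $N$, because $R^N$ has points close to $(q,z)$. It is thus enough to show that a crossing exists almost surely.

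On $\{\tau=\eta\}$ this follows from (R3), with $(q,z)=(\tau,X_\tau)$. Suppose that $\tau>\eta$ and that there is no crossing. By (R1) there is $s'\in(\tau,\tau+\delta]$ with $X_{s'}\neq X_\tau$, and by symmetry we may assume $X_{s'}>X_\tau$. Choose a rational $w\in(X_\tau,X_{s'})$ and put
\[
a_w(t):=\sup\{z\le w:(t,z)\in R\}.
\]
This function is non-decreasing and right-continuous. If $X_t<a_w(t)$ for some $t\in(\eta,s')$, then $(t,a_w(t))$ yields a crossing, with $s$ slightly larger than $t$. Hence $X\ge a_w$ on $(\eta,s')$. But $X_\tau\le a_w(\tau)$, so $X-a_w$ has a local minimum with value $0$ at $\tau$. By (R2), applied to the countably many functions $a_w$, this has probability zero.
\end{proof}

From now on $\mu^N$ denotes the image of $\mu$ under the map sending $x$ to the nearest point of $N^{-1}\mathbb Z\cap[-N,N]$ which lies between $0$ and $x$. It has finite support, $\mu^N\Rightarrow\mu$, and its tail function is at most $\bar\mu$.

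\subsection{Barriers with Finitely Many Levels}
We call $x$ a \emph{level} of a barrier if $r(x)<\infty$.

\begin{lemma}\label{lem:finite}
Let $(X,\eta)$ be regular and $\mu=\sum_{i=1}^nw_i\delta_{x_i}$, where $x_1<\dots<x_n$ and $w_i>0$.
\begin{enumerate}[(i)]
\item For each $T\ge0$, the law $\mu$ is embedded by a barrier with levels $x_1,\dots,x_n$ and $\min_ir(x_i)=T$.
\item Let $\eta=0$, $X_0=0$ and $n\ge2$. For some $m\in(x_1,x_n)$, the law $\mu$ is embedded in $m+X$ by a barrier with levels $x_1,\dots,x_n$ and $r(x_1)=r(x_n)=0$. If $\mu$ and the law of $X$ are symmetric, we can take $m=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
A vector $(r_i)\in[0,\infty]^n$ with a finite entry defines the barrier $\bigcup_i[r_i,\infty)\times\{x_i\}$. Let $D_i$ be the probability of stopping at $x_i$, minus $w_i$. Then $\sum_iD_i=0$, and $D_i$ is continuous in $r$ by Lemma \ref{lem:limit}. Increasing $r_j$ does not decrease $D_i$ for $i\ne j$, since a path stopped at $x_i$ is still stopped there.

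(i) Consider the set of all $r\in[T,\infty]^n$ such that $\min_ir_i=T$ and such that, for each $i$, either $r_i=T$ or $D_i\ge0$. This set is compact and contains $(T,\dots,T)$. Let $r$ maximise $\sum_i\arctan r_i$ on it. If $D\ne0$, there are $i,j$ with $D_i<0<D_j$. Then $r_i=T$ and $r_j<\infty$, and a small increase of $r_j$ keeps us in the set. This contradicts maximality.

(ii) Put $r_1=r_n=0$ and regard $D$ as a function of $(m,r_2,\dots,r_{n-1})\in[x_1,x_n]\times[0,\infty]^{n-2}$. It is continuous, as a change of $m$ amounts to a translation of the barrier. Identify $[0,\infty]$ with $[0,\pi/2]$ through $\arctan$. Consider the map which adds $D_1-D_n$ to $m$, adds $D_i$ to $\arctan r_i$, and projects the result back onto the box. By Brouwer's theorem it has a fixed point.

We have $D_1-D_n>0$ when $m=x_1$, and $D_1-D_n<0$ when $m=x_n$. So at the fixed point $m\in(x_1,x_n)$ and $D_1=D_n$. For $1<i<n$ the value $r_i=\infty$ is excluded, since it gives $D_i=-w_i$. Hence $D_i\le0$, with equality unless $r_i=0$. It follows that $D_1=D_n\ge0$, so both $x_1$ and $x_n$ are reached with positive probability. This rules out $r_i=0$ for $1<i<n$, and therefore $D=0$.

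In the symmetric case the map preserves the convex set $\{m=0,\ r_i=r_{n+1-i}\}$, and we take a fixed point there.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
For (i), apply Lemma \ref{lem:finite} (i) to $\mu^N$ with $T=0$. The barriers meet a fixed compact set, so a subsequence converges to a Root barrier. By Lemma \ref{lem:limit} it embeds $\mu$. Part (iii) is trivial if $a=b$. Otherwise it follows in the same way from Lemma \ref{lem:finite} (ii), along a subsequence on which the starting points converge.

For (ii) we use the argument of Loynes \cite{Lo}. Let $R,R'$ both embed $\mu$, and let $\sigma=\tau\wedge\tau'$ be the hitting time of $R\cup R'$. If $X_\sigma\in\{r\le r'\}$ then $\sigma=\tau$, and otherwise $\sigma=\tau'$. So the law of $X_\sigma$ is at most $\mu$ on both $\{r\le r'\}$ and its complement, and hence equals $\mu$. We can therefore choose an increasing sequence of barriers embedding $\mu$ along which $\E[\arctan\tau]$ tends to its infimum over all Root solutions. By Lemma \ref{lem:limit}, the closure of their union embeds $\mu$ and attains the infimum. Taking the union with any other solution shows that its hitting time is the smallest.
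\end{proof}

\subsection{The Core Argument}
If $\mu$ has unbounded support, the approximating barriers may converge to the empty set. The following observation controls this: a level which becomes active early traps all surviving mass above it, and a light tail leaves no room for that mass.

Given times $t_0<t_1<\cdots$ and heights $\beta_0\le\beta_1\le\cdots$ with $\beta_j\to\infty$, define
\begin{equation}\label{eq:Ej}
E_j:=\{X>\beta_i\text{ on }[t_i,t_{i+1}]\text{ for }i=0,\dots,j\}.
\end{equation}

\begin{lemma}\label{lem:core}
Let a barrier with finitely many levels embed the law $\nu$. Let $A$ be an event on which $\eta\le t_0$, and on which $X$ is not stopped before time $t_0$ at a level $\le\beta_0$. If
\[
\P[A\cap E_j]>\nu((\beta_{j-1},\infty))\qquad\text{for all }j\ge1,
\]
then $r(x)>t_0$ for all $x>\beta_0$.
\end{lemma}

\begin{proof}
For $x>\beta_0$ let $j(x)\ge1$ be the index with $\beta_{j(x)-1}<x\le\beta_{j(x)}$. We show that $r(x)>t_{j(x)}$. Suppose not, let $x$ be the smallest level above $\beta_0$ for which this fails, and put $j=j(x)$.

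On $A\cap E_j$ the process is not stopped by time $t_j$ at any level $x'<x$. For $x'\le\beta_0$ this is guaranteed by $A$ before $t_0$ and by $E_j$ from $t_0$ on. For $\beta_0<x'<x$ and $i=j(x')\le j$, we have $r(x')>t_i$, while $X>\beta_i\ge x'$ on $[t_i,t_j]$.

So on $A\cap E_j$, either $\tau\le t_j$ and $X_\tau\ge x$, or $\tau>t_j$. In the second case $X_{t_j}>x$ and $t_j\ge\eta\vee r(x)$. The path then cannot pass below $x$ without being stopped, and again $X_\tau\ge x$. Thus $\P[A\cap E_j]\le\nu([x,\infty))\le\nu((\beta_{j-1},\infty))$, a contradiction.
\end{proof}

\section{Estimates for Self-Similar Volterra Processes}\label{sec:gauss}

For the rest of the paper $X$ is as in Definition \ref{def:V}. Unless stated otherwise, the positive constants $c$ and $C$ depend only on the law of $X$ and on the exponents under consideration. They may change from line to line.

Besides the standard results of Slepian, Fernique and Cameron--Martin, we use two facts about Gaussian measures. They are log-concave \cite{Bo}. Moreover, a Gaussian vector with non-negative covariances is \emph{associated}, that is, any two non-decreasing square-integrable functions of it have non-negative covariance \cite{Pi}. The events below are monotone limits of finite-dimensional ones, so these inequalities apply to them.

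\subsection{The Lamperti Transform}
The process $Z(u):=e^{-Hu}X_{e^u}$, $u\in\R$, is stationary with unit variance. Put
\[
k(u):=\E[Z(0)Z(u)],\qquad Z^i(u):=\E[Z(u)\mid\F_{e^i}].
\]
By scaling, $Z^i(i+\cdot)$ has the same law as $Z^0$.

\begin{lemma}\label{lem:memory}
After decreasing $\kappa$ we have $0<k(u)\le Ce^{-\kappa|u|}$. Moreover $Z^0$ has a continuous version and, for every $q\ge1$,
\begin{equation}\label{eq:memory}
\Big\|\max_{[d,d+1]}|Z^0|\Big\|_{L^q}\le Ce^{-\kappa d},\qquad d=-1,0,1,\dots
\end{equation}
The pair $(X,0)$ is regular.
\end{lemma}

\begin{proof}
We have $k>0$ because $f>0$. We may assume $\kappa\le1$. For $u\ge0$,
\[
k(u)^2=\E[Z(0)Z^0(u)]^2\le\E[Z^0(u)^2]=\int_0^{e^{-u}}f^2\le Ce^{-\kappa u}.
\]
Conditional expectation contracts $L^2$, so for $u,v\in[d,d+1]$ condition \eqref{eq:V} gives
\[
\E[(Z^0(u)-Z^0(v))^2]\le C\min\{e^{-\kappa d},|u-v|^\kappa\}\le Ce^{-\kappa d/2}|u-v|^{\kappa/2}.
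\]
Kolmogorov's criterion yields \eqref{eq:memory} with $\kappa/4$ in place of $\kappa$.

As $k(u)\to0$, the Gaussian process $Z$ is ergodic. It therefore exceeds $1$ and falls below $-1$ at times tending to $+\infty$, and also at times tending to $-\infty$. The increments of $X$ are non-degenerate because its variance is strictly increasing. This gives (R1), and (R3) for $\eta=0$. Lemma \ref{lem:R2} gives (R2).
\end{proof}

\subsection{A Maximal Inequality}
For fractional Brownian motion, inequalities of the following type are due to Novikov and Valkeila \cite{NV} and to Yaskov \cite{Ya}. We include a proof for our class.

\begin{proposition}\label{prp:bdg}
For $p>0$ and every finite stopping time $\sigma$ we have $\E[\max_{t\le\sigma}|X_t|^p]\le C\,\E[\sigma^{pH}]$.
\end{proposition}

\begin{proof}
For $l\in\mathbb Z$ and $d\ge0$ let $\xi_{l,d}:=\max_{[l,l+1]}|Z^{l-d+1}-Z^{l-d}|$. This variable is independent of $\F_{e^{l-d}}$, and each of its $L^q$ norms is at most $Ce^{-\kappa d}$ by \eqref{eq:memory}. Telescoping gives
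\[
\max_{[l,l+1]}|Z|\le\sum_d\xi_{l,d}\le C\sup_de^{\kappa d/4}\xi_{l,d},
\]
and hence
\[
\max_{t\le\sigma}|X_t|^p\le C\sum_{l,d}e^{pHl+p\kappa d/4}\,\1_{\sigma>e^l}\,\xi_{l,d}^p .
\]
Let $\delta:=\min\{1/2,\kappa/(2H)\}$. Since $\{\sigma>e^l\}\subseteq\{\sigma>e^{l-d}\}\in\F_{e^{l-d}}$, H\"older's inequality and independence give
\[
\E[\1_{\sigma>e^l}\,\xi_{l,d}^p]\le C\,\P[\sigma>e^l]^{1-\delta}\,\P[\sigma>e^{l-d}]^{\delta}\,e^{-p\kappa d}.
\]
With $w_l:=e^{pHl}\P[\sigma>e^l]$ we conclude, using H\"older's inequality once more, that
\[
\E\Big[\max_{t\le\sigma}|X_t|^p\Big]\le C\sum_de^{-p\kappa d/4}\sum_lw_l^{1-\delta}w_{l-d}^\delta\le C\sum_lw_l\le C\,\E[\sigma^{pH}].\qedhere
\]
\end{proof}

\subsection{Persistence above a Moving Boundary}
For $a=(a_0,\dots,a_{n-1})\in\R^n$ let
\[
\Pi_n(a):=\P[Z\ge a_i\text{ on }[i,i+1]\text{ for }i=0,\dots,n-1].
\]
We need these probabilities up to constant factors, since an error $T^{o(1)}$ as in \eqref{eq:gamma} would not locate the criterion.

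For fractional Brownian motion, part (ii) below is contained in the sharp asymptotics of M\"onch \cite{Moe} for $H<1/2$ and of Hashorva and Novikov \cite{HN} for all $H$. The latter also use concavity of the log-probability on the Lamperti scale, and prove a gradient bound akin to (i). For Brownian motion, (i) and (iii) correspond to Uchiyama's integral test \cite{Uc}.

\begin{proposition}\label{prp:pers}
The following hold with constants independent of $n$.
\begin{enumerate}[(i)]
\item $|\log\Pi_n(a)-\log\Pi_n(a')|\le C\sum_i|a_i-a_i'|$ for all $a,a'\in(-\infty,1]^n$.
\item There is $\gamma>0$ with $ce^{-\gamma n}\le\Pi_n(0)\le e^{-\gamma n}$, and it satisfies \eqref{eq:gamma}.
\item If $a\in[0,1]^n$ and $a_{i+1}\ge e^{-H}a_i$ for all $i$, then $\Pi_n(a)\le C\exp(-\gamma n-c\sum_ia_i)$.
\item $\P[B\cap\{Z\ge0\text{ on }[0,n]\}]\le C\,\P[B]^{1/2}e^{-\gamma n}$ for all $B\in\F_1$.
\end{enumerate}
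\end{proposition}

\begin{proof}
Write $\varphi:=\log\Pi_n$ and $A:=\{Z\ge0\text{ on }[0,n]\}$.

(i) The process $Z$ is the sum of $Z(0)k$ and a process independent of $Z(0)$. As $k>0$, we get $\P[\min_{[0,1]}Z\ge z]>0$ for every $z$. So $\varphi$ is finite by association, and it is concave by log-concavity. It is non-increasing in each coordinate. By association, moving one coordinate from $1$ to $2$ lowers $\varphi$ by at most $-\log\P[\min_{[0,1]}Z\ge2]$. By concavity this number bounds the slope in that coordinate on all of $(-\infty,1]$.

(ii) We claim that
\begin{equation}\label{eq:mult}
\Pi_n(0)\Pi_{n'}(0)\le\Pi_{n+n'}(0)\le C\,\Pi_n(0)\Pi_{n'}(0).
\end{equation}
The first inequality is association. For the second, let $I=[0,n]$, $J=[n,n+n']$ and $g(u)=Ce^{-\kappa|u-n|}$, with $C$ such that $k(v-u)\le g(u)g(v)$ for $u\in I$ and $v\in J$. Take a copy $Z'$ of $Z$ and standard normal variables $\xi,\xi'$, all independent of each other and of $Z$. On the disjoint union of $I$ and $J$ consider the two processes
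\[
\big((Z+\xi g)|_I,\ (Z+\xi'g)|_J\big)\qquad\text{and}\qquad\big((Z+\xi g)|_I,\ (Z'+\xi g)|_J\big).
\]
Their covariances agree on $I\times I$ and $J\times J$, and the second has the larger covariance on $I\times J$. By Slepian's inequality the second is at least as likely to be non-negative. For the first process this probability is at least $\Pi_{n+n'}(0)/4$. For the second it is at most $\E[e^{C|\xi|}]\,\Pi_n(0)\Pi_{n'}(0)$, by (i). This proves \eqref{eq:mult}.

Fekete's lemma now gives the stated bounds for some $\gamma\ge0$. Ergodicity implies $\Pi_n(0)\to0$, so $\gamma>0$. Finally, $\P[X\ge-1\text{ on }[0,e^n]]$ is at least $\P[X\ge-1\text{ on }[0,1]]\,\Pi_n(0)\ge c\,\Pi_n(0)$ by association, and at most $\Pi_n((-e^{-Hi})_i)\le C\,\Pi_n(0)$ by (i).

(iii) By concavity there is $v\in\R^n$ with $\varphi(a)\le\varphi(0)-v\cdot a$ for all $a\in\R^n$. By monotonicity and (i) we have $0\le v_i\le C$. We need a lower bound on $v$.

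Fix $j\in\{0,\dots,n-1\}$ and let $g_i:=\max_{u\in[i,i+1]}k(u-j)$. For $s>0$, the Cameron--Martin formula and Jensen's inequality give
\begin{align*}
\Pi_n(-sg)&\ge\P[Z+sk(\cdot-j)\ge0\text{ on }[0,n]]=\E\big[\1_Ae^{sZ(j)-s^2/2}\big]\\
&\ge\Pi_n(0)\exp\big(s\,\E[Z(j)\mid A]-s^2/2\big).
\end{align*}
Letting $s\downarrow0$ and using association, we find
\[
v\cdot g\ge\E[Z(j)\mid A]=\E[Z(j)^+\mid A]\ge\E[Z(j)^+]=(2\pi)^{-1/2}.
\]
Since $g_i\le Ce^{-\kappa|i-j|}$ and $v_i\le C$, there is an integer $L$, independent of $j$ and $n$, with $\sum_{|i-j|\le L}v_i\ge c$. For $j\ge L$ and $|i-j|\le L$ the assumption on $a$ gives $a_i\ge e^{-2LH}a_{j-L}$. Hence
\[
(2L+1)\,v\cdot a\ge\sum_{j=L}^{n-1}\sum_{|i-j|\le L}v_ia_i\ge c\sum_{j=L}^{n-1}a_{j-L}\ge c\Big(\sum_ia_i-L\Big),
\]
and (iii) follows.

(iv) Let $\tilde Z^0$ be a copy of $Z^0$ independent of $W$. Then $\tilde Z:=Z-Z^0+\tilde Z^0$ has the law of $Z$ and is independent of $\F_1$. Let $h_i$ and $\tilde h_i$ be the maxima of $|Z^0|$ and $|\tilde Z^0|$ on $[i,i+1]$. By \eqref{eq:memory} and Markov's inequality there is $K$ such that
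\[
\Gamma:=\{\tilde h_i\le Ke^{-\kappa i/2}\text{ for all }i\ge0\}
\]
has probability at least $1/2$. On $A\cap\Gamma$ we have $\tilde Z\ge-h_i-Ke^{-\kappa i/2}$ on $[i,i+1]$ for $i<n$. With $S:=\sum_{i\ge0}h_i$, part (i) therefore gives
\[
\P[A\mid\F_1]\le2\,\P[A\cap\Gamma\mid\F_1]\le Ce^{CS}\,\Pi_n(0).
\]
By \eqref{eq:memory}, $S$ is an almost surely finite seminorm of a Gaussian process, so it has all exponential moments by Fernique's theorem. The Cauchy--Schwarz inequality completes the proof.
\end{proof}

\section{The Existence Criterion}\label{sec:criterion}

\subsection{Sufficiency}
For $y\ge0$ write $\Lambda_y:=\int_y^\infty\bar\mu(z)^{1/\theta}\di z$. We choose the heights in Lemma \ref{lem:core} from the quantiles of $\mu$.

\begin{lemma}\label{lem:heights}
There are constants $\delta,c_1\in(0,1)$ and $C_0\ge1$, depending only on the law of $X$, with the following property. Let $\alpha\in(0,1]$, $y,t>0$ and $m\in\R$ satisfy
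\[
\bar\mu(y)\le\delta\alpha\qquad\text{and}\qquad t^H\ge C_0\big(y+m^-+\alpha^{-1/\theta}\Lambda_y\big).
\]
Put $t_j=te^j$. Then there are heights $y=\beta_0\le\beta_1\le\cdots\to\infty$ such that the events \eqref{eq:Ej}, formed with $m+X$, satisfy
\[
\P[E_j]\ge c_1e^{-\gamma j}\qquad\text{and}\qquad\bar\mu(\beta_{j-1})\le\tfrac12\alpha c_1e^{-\gamma j},\qquad j\ge1 .
\]
\end{lemma}

\begin{proof}
By Proposition \ref{prp:pers} (i) and (ii) there is $c_1$ such that $\Pi_{j+1}(a)\ge c_1e^{-\gamma j}$ whenever $a_i\ge0$ and $\sum_ia_i\le1$. Let $\delta:=c_1e^{-\gamma}/2$ and
\[
q_j:=\inf\{z\ge y:\bar\mu(z)\le\delta\alpha e^{-\gamma j}\},\qquad\beta_j:=q_j+jy .
\]
Then $\beta_0=y$, and the bound on $\bar\mu(\beta_{j-1})$ follows from right-continuity of $\bar\mu$. Since $e^{-Hj}=(e^{-\gamma j})^{1/\theta}$, summing a geometric series gives
\[
\sum_{j\ge0}e^{-Hj}(q_j-y)=\int_y^\infty\sum_{j\ge0}e^{-Hj}\,\1_{\delta\alpha e^{-\gamma j}<\bar\mu(z)}\,\di z\le C(\delta\alpha)^{-1/\theta}\Lambda_y .
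\]
So for $C_0$ large the numbers $a_i:=2(\beta_i+m^-)t^{-H}e^{-Hi}$ have sum at most $1$. The event $E_j$ occurs if $Z(\log t+\cdot)\ge a_i$ on $[i,i+1]$ for all $i\le j$. By stationarity, $\P[E_j]\ge c_1e^{-\gamma j}$.
\end{proof}

\begin{proposition}\label{prp:suff}
Let $\Lambda(\mu)<\infty$ and let $\eta$ be a finite stopping time satisfying (R3). Then \eqref{dSEP} has a Root solution.
\end{proposition}

\begin{proof}
Fix $y>0$ with $\bar\mu(y)\le\delta$. For all large $t$, Lemma \ref{lem:heights} applies with $\alpha=1$ and $m=0$. On $E_j$ the process is positive on $[t,te^{j+1}]$, and $\{\eta>t\}\in\F_t$. So Proposition \ref{prp:pers} (iv) and scaling give
\[
\P[\{\eta>t\}\cap E_j]\le C\,\P[\eta>t]^{1/2}e^{-\gamma j}.
\]
We can therefore fix $t$ so large that
\[
\P[\{\eta\le t\}\cap E_j]>\tfrac12c_1e^{-\gamma j}\ge\bar\mu(\beta_{j-1})\qquad\text{for all }j\ge1 .
\]
The same estimates hold for $-X$.

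By Lemma \ref{lem:finite} (i), $\mu^N$ is embedded by a barrier $R^N$ with finitely many levels and $\min r^N=t$. Lemma \ref{lem:core} with $A=\{\eta\le t\}$, applied to $X$ and to $-X$, shows that $r^N(x)>t$ for $|x|>y$. Hence every $R^N$ meets $\{t\}\times[-y,y]$. A subsequence converges to a Root barrier, which embeds $\mu$ by Lemma \ref{lem:limit}.
\end{proof}

\subsection{Necessity}

\begin{proposition}\label{prp:nec}
Let $\tau$ be the hitting time of any Root barrier, with $\eta=0$. Then the law $\mu$ of $X_\tau$ satisfies $\Lambda(\mu)<\infty$.
\end{proposition}

\begin{proof}
By symmetry it is enough to show that $\int_0^\infty\P[X_\tau>y]^{1/\theta}\di y<\infty$. By scaling we may assume that the barrier meets $[0,1]\times[-1,1]$. For $j\ge0$ define
\[
b_j:=\max\{x\le e^{Hj}:r(x)\le e^j\},\qquad a_j:=b_j^+e^{-H(j+1)},\qquad S_j:=\sum_{i<j}a_i .
\]
The sequence $(b_j)$ is non-decreasing and $b_0\ge-1$. Moreover $a_j\in[0,1]$ and $a_{j+1}\ge e^{-H}a_j$. Let $b(t):=b_i$ for $t\in[e^i,e^{i+1})$, and let $\sigma:=\inf\{t\ge1:X_t\le b(t)\}$. On $\{\sigma\ge e^j\}$ we have $Z\ge a_i-e^{-Hi}$ on $[i,i+1]$ for all $i<j$. By Proposition \ref{prp:pers} (i) and (iii) there is $c_2>0$ with
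\begin{equation}\label{eq:sigma}
\P[\sigma\ge e^j]\le Ce^{-\gamma j-c_2S_j}.
\end{equation}

Suppose that $X_\tau>b_j$. For $i<j$ the path avoids $b_i$ during $[e^i,\tau)$ and ends above $b_i$, so it stays above $b_i$ during that interval. Hence $\sigma\ge\tau\wedge e^j$. If in addition $\tau<e^j$, then $r(X_\tau)<e^j$, and the definition of $b_j$ forces $X_\tau>e^{Hj}$. Thus
\[
\{X_\tau>b_j\}\subseteq\{\sigma\ge e^j\}\cup\Big\{\max_{t\le\sigma\wedge e^j}|X_t|>e^{Hj}\Big\}.
\]
Choose $q$ with $qH>\gamma+c_2$. Markov's inequality and Proposition \ref{prp:bdg} give
\[
\P[X_\tau>b_j]\le Ce^{-qHj}\,\E[(\sigma\wedge e^j)^{qH}]\le C\sum_{i=0}^je^{-qH(j-i)}\,\P[\sigma\ge e^i]\le Ce^{-\gamma j-c_2S_j}.
\]
The last step uses \eqref{eq:sigma} and $S_j-S_i\le j-i$.

Every level of the barrier is at most $\sup_jb_j$, and so is $X_\tau$. Using $\gamma/\theta=H$ and $S_{j+2}\le S_j+2$, we obtain
\begin{align*}
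\int_0^\infty\P[X_\tau>y]^{1/\theta}\di y&\le b_0^++\sum_{j\ge0}b_{j+1}^+\,\P[X_\tau>b_j]^{1/\theta}\\
&\le1+C\sum_{j\ge0}(S_{j+2}-S_{j+1})\,e^{-c_2S_{j+2}/\theta}\le1+C\int_0^\infty e^{-c_2s/\theta}\,\di s<\infty .\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:criterion} and Corollary \ref{cor:multi}]
The pair $(X,0)$ is regular by Lemma \ref{lem:memory}. The theorem thus follows from Propositions \ref{prp:suff} and \ref{prp:nec} together with Theorem \ref{thm:general} (ii). For fractional Brownian motion every finite stopping time satisfies (R3) by \cite{Pe}. So Proposition \ref{prp:suff} can be applied with $\eta=\tau_{k-1}$ for $k=1,\dots,n$ in turn.
\end{proof}

\section{Centred Root Solutions and their Moments}\label{sec:centred}

We now use the core argument in the opposite direction. The barriers of Lemma \ref{lem:finite} (ii) have their extreme levels active from time $0$. They violate the conclusion of Lemma \ref{lem:core}, so its hypothesis must fail, and little mass can survive for a long time.

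\subsection{A Uniform Bound for Finitely Many Atoms}
In this subsection $\mu$ has atoms $x_1<\dots<x_n$ with $n\ge2$, and $m$ and $r$ are as in Lemma \ref{lem:finite} (ii). We write
\[
Y:=m+X,\qquad G(t):=\P[\tau>t],\qquad\Lambda:=\Lambda(\mu),\qquad\Psi(y):=(\Lambda_{y/2}/y)^\theta .
\]
Since $\frac y2\,\bar\mu(y)^{1/\theta}\le\Lambda_{y/2}\le\Lambda$, we have
\begin{equation}\label{eq:Psi}
2^{-\theta}\bar\mu(y)\le\Psi(y)\le(\Lambda/y)^\theta .
\end{equation}
For $t,y>0$ let $A^+(t,y)$ be the event that $Y>x$ on $[r(x),t]$ for every level $x\le y$ with $r(x)\le t$. Likewise, let $A^-(t,y)$ be the event that $Y<x$ on $[r(x),t]$ for every level $x\ge-y$ with $r(x)\le t$.

\begin{lemma}\label{lem:onesided}
If $t^H\ge2C_0(y+m^-)$, then $\P[A^+(t,y)]\le C\Psi(y)$. The same holds for $A^-$, with $m^+$ in place of $m^-$.
\end{lemma}

\begin{proof}
Let $A:=A^+(t,y)$ and assume $\alpha:=\P[A]>0$. Suppose that both $\bar\mu(y)\le\delta\alpha$ and $t^H\ge2C_0\alpha^{-1/\theta}\Lambda_y$. Then Lemma \ref{lem:heights} applies. The events $A$ and $E_j$ are increasing in the path, so association gives
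\[
\P[A\cap E_j]\ge\alpha c_1e^{-\gamma j}>\bar\mu(\beta_{j-1}),\qquad j\ge1.
\]
On $A$ the process is not stopped by time $t$ at a level $\le y$. Lemma \ref{lem:core} therefore shows that $r(x)>t$ for all $x>y$. As $r(x_n)=0$, we get $x_n\le y$. But then $A$ requires $m=Y_0>x_n$, which is false.

Hence $\alpha\le\bar\mu(y)/\delta$ or $\alpha\le(2C_0\Lambda_y/t^H)^\theta\le\Psi(y)$, and \eqref{eq:Psi} gives the claim. The statement for $A^-$ follows by reflection.
\end{proof}

\begin{lemma}\label{lem:recursion}
There are constants $C_1,C_2$, depending only on the law of $X$, such that
\begin{equation}\label{eq:rec}
G(et)\le C_2\,\eps\,G(t)+C_2\Psi(\eps t^H)\qquad\text{whenever }0<\eps\le\frac1{4C_0}\text{ and }t^H\ge C_1\Lambda .
\end{equation}
\end{lemma}

\begin{proof}
We first show that $|m|\le C\Lambda$. By reflection assume $m\ge0$. Take $y=K\Lambda$ and $t^H=2C_0y$. By Lemma \ref{lem:onesided} and \eqref{eq:Psi}, a large constant $K$ ensures that $\P[A^+(t,y)]<1/2$. This event contains $\{\min_{[0,t]}X>y-m\}$. By scaling $m-y\le Ct^H$, so $m\le C\Lambda$.

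Choose $C_1$ such that $C_1\Lambda\ge4C_0|m|$. Let $\eps$ and $t$ be as in \eqref{eq:rec} and put $y=\eps t^H$. Then Lemma \ref{lem:onesided} applies to both $A^+(t,y)$ and $A^-(t,y)$.

On $\{\tau>t\}$ let $x<Y_t<x'$ be the nearest levels at which $r\le t$. They exist because $r(x_1)=r(x_n)=0$. The path has not visited any level $z$ during $[r(z),t]$. Consequently $A^+(t,y)$ occurs if $x'>y$, and $A^-(t,y)$ occurs if $x<-y$. In the remaining case $Y$ stays in $[-y,y]$ from time $t$ until it is stopped. Therefore
\[
G(et)\le\P[A^+(t,y)]+\P[A^-(t,y)]+\P[\tau>t,\ |Y_{et}|\le y].
\]
Given $\F_t$, the variable $Y_{et}$ is Gaussian with variance $(et)^{2H}\int_{1/e}^1f^2$. The last term is thus at most $C\eps\,G(t)$.
\end{proof}

\subsection{Recovering General Laws}

\begin{proof}[Proof of Theorem \ref{thm:centred}]
The result is trivial for a Dirac mass. Otherwise we translate $\mu$ so that $0$ is a median; no translation is needed if $\mu$ is symmetric. For large $N$ let $m^N$, $R^N$ and $\tau^N$ be given by Lemma \ref{lem:finite} (ii) for $\mu^N$. The tails of $\mu^N$ are dominated by those of $\mu$. So, with $\Lambda$ and $\Psi$ now computed from $\mu$, we have $|m^N|\le C\Lambda$, and each $G^N(t):=\P[\tau^N>t]$ satisfies \eqref{eq:rec}.

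Fix an admissible $\eps$ with $C_2\eps e^\gamma\le1/2$. Then \eqref{eq:rec} gives
\begin{equation}\label{eq:rec2}
(et)^\gamma G^N(et)\le\tfrac12t^\gamma G^N(t)+C\,(\Lambda_{\eps t^H/2})^\theta,\qquad t^H\ge C_1\Lambda .
\end{equation}
By iteration, $t^\gamma G^N(t)\le C\Lambda^\theta$ for all $t$ and $N$. The points $(\tau^N,m^N+X_{\tau^N})\in R^N$ are therefore tight, and the barriers meet a fixed compact set. Along a subsequence $m^N\to m$ and $R^N\to R\neq\emptyset$. Lemma \ref{lem:limit}, applied to the barriers translated by $-m^N$, shows that $\tau^N$ converges almost surely to the hitting time $\tau$ of $R$ by $Y:=m+X$. Hence $Y_\tau\sim\mu$. For symmetric $\mu$ we take $m^N=0$, which gives (iii).

The function $G(t):=\P[\tau>t]$ inherits \eqref{eq:rec} and \eqref{eq:rec2}, first outside a countable set and then everywhere by right-continuity. So $\ell:=\limsup_{t\to\infty}t^\gamma G(t)$ is finite and satisfies $\ell\le\ell/2$. This proves (i).

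For (ii), let $p>\theta$ and assume that $V:=\int|x|^p\mu(\di x)$ is finite. Choose an admissible $\eps$ with $C_2\eps e^{pH}\le1/2$, and put $I(T):=\int_0^Tt^{pH-1}G(t)\,\di t$. Integrating \eqref{eq:rec} gives
\[
I(T)\le I(eT)\le C\Lambda^p+\tfrac12I(T)+C\int_0^\infty y^{p-1}\Psi(y)\,\di y .
\]
From $\bar\mu(z)\le\min\{1,Vz^{-p}\}$ we get $\Lambda^p\le CV$. Next fix $p'\in(\theta,p)$. For $z\ge y/2$ we have $\bar\mu(z)\le z^{-p'}\int_{|x|>y/2}|x|^{p'}\mu(\di x)$, and so
\[
\Psi(y)\le Cy^{-p'}\int_{|x|>y/2}|x|^{p'}\mu(\di x).
\]
By Fubini's theorem, $\int_0^\infty y^{p-1}\Psi(y)\,\di y\le CV$. Letting $T\to\infty$ we obtain $\E[\tau^{pH}]\le CV$.

Since $0$ is a median, $|c|^p\le2\int|x-c|^p\mu(\di x)$ for every $c\in\R$. Hence $V\le CM_p(\mu)$, whether or not $V$ is finite, and the first inequality in (ii) follows. If the law of $X_\sigma$ is a translate of $\mu$, then $M_p(\mu)\le\E[|X_\sigma|^p]$, and Proposition \ref{prp:bdg} gives the second.

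For (iv), let $[a,b]$ be the interval and allow constants to depend on $\mu$. The extreme atoms of $\mu^N$ converge to $a$ and $b$, so $r(a)=r(b)=0$ and $m\in[a,b]$. Let $J$ be a component of the open set $\{x\in(a,b):r(x)>t\}$. Since $Y_\tau\in J$ implies $\tau>t$, we have $\mu(J)\le G(t)$. Thus $J$ has length at most $CG(t)$.

On $\{\tau>t+s\}$, the variable $Y_{t+s}$ lies in the same component as $Y_t$. The Mandelbrot--Van Ness representation shows that $\operatorname{Var}(X_{t+s}\mid\F_t)\ge cs^{2H}$. It follows that
\[
G(t+s)\le C\,G(t)^2s^{-H}.
\]
So $G(t)\le2^{-j}$ implies $G(t+s_j)\le2^{-j-1}$, where $s_j:=(2^{1-j}C)^{1/H}$. Hence $\tau\le\sum_{j\ge0}s_j<\infty$ almost surely.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BCH} M.~Beiglb\"ock, A.~M.~G. Cox, and M.~Huesmann. Optimal transport and Skorokhod embedding. \emph{Invent. Math.}, 208:327--400, 2017.

\bibitem{Bo} V.~I. Bogachev. \emph{Gaussian Measures}. American Mathematical Society, 1998.

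\bibitem{CG} A.~M.~G. Cox and A.~M. Grass. Delayed switching identities and multi-marginal solutions to the Skorokhod embedding problem. arXiv:2312.04218, 2023.

\bibitem{COT} A.~M.~G. Cox, J.~Ob{\l}\'oj, and N.~Touzi. The Root solution to the multi-marginal embedding problem: an optimal stopping and time-reversal approach. \emph{Probab. Theory Related Fields}, 173:211--259, 2019.

\bibitem{CW} A.~M.~G. Cox and J.~Wang. Root's barrier: construction, optimality and applications to variance options. \emph{Ann. Appl. Probab.}, 23:859--894, 2013.

\bibitem{DU} L.~Decreusefond and A.~S. \"Ust\"unel. Stochastic analysis of the fractional Brownian motion. \emph{Potential Anal.}, 10:177--214, 1999.

\bibitem{GOZ} P.~Gassiat, H.~Oberhauser, and C.~Z. Zou. A free boundary characterisation of the Root barrier for Markov processes. \emph{Probab. Theory Related Fields}, 180:33--69, 2021.

\bibitem{HN} E.~Hashorva and S.~Novikov. Sharp persistence asymptotics for fractional Brownian motion. arXiv:2612.33510, 2026.

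\bibitem{KS} A.~Klump and M.~Savov. Conditions for existence and uniqueness of the inverse first-passage time problem applicable for L\'evy processes and diffusions. Preprint, 2023.

\bibitem{Lo} R.~M. Loynes. Stopping times on Brownian motion: some properties of Root's construction. \emph{Z. Wahrsch. Verw. Gebiete}, 16:211--218, 1970.

\bibitem{Mo} G.~M. Molchan. Maximum of a fractional Brownian motion: probabilities of small values. \emph{Comm. Math. Phys.}, 205:97--111, 1999.

\bibitem{Moe} C.~M\"onch. Local structure at the maximum and sharp persistence asymptotics of rough fractional Brownian motion. arXiv:2607.21374, 2026.

\bibitem{NV} A.~Novikov and E.~Valkeila. On some maximal inequalities for fractional Brownian motions. \emph{Statist. Probab. Lett.}, 44:47--54, 1999.

\bibitem{Ob} J.~Ob{\l}\'oj. The Skorokhod embedding problem and its offspring. \emph{Probab. Surv.}, 1:321--390, 2004.

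\bibitem{Pe} R.~Peyre. Fractional Brownian motion satisfies two-way crossing. \emph{Bernoulli}, 23:3571--3597, 2017.

\bibitem{Pi} L.~D. Pitt. Positively correlated normal variables are associated. \emph{Ann. Probab.}, 10:496--499, 1982.

\bibitem{Root} D.~H. Root. The existence of certain stopping times on Brownian motion. \emph{Ann. Math. Statist.}, 40:715--718, 1969.

\bibitem{Rost} H.~Rost. Skorokhod stopping times of minimal variance. In \emph{S\'eminaire de Probabilit\'es X}, pages 194--208. Springer, 1976.

\bibitem{Sk} A.~V. Skorokhod. \emph{Studies in the Theory of Random Processes}. Addison-Wesley, 1965.

\bibitem{Uc} K.~Uchiyama. Brownian first exit from and sojourn over one sided moving boundary and application. \emph{Z. Wahrsch. Verw. Gebiete}, 54:75--116, 1980.

\bibitem{Wa} J.~Wang. Minimal Root's embeddings for general starting and target distributions. \emph{Stochastic Process. Appl.}, 130:521--544, 2020.

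\bibitem{Ya} P.~Yaskov. A maximal inequality for fractional Brownian motions. \emph{J. Math. Anal. Appl.}, 472:11--21, 2019.

\end{thebibliography}
\end{document}
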